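\documentclass[12pt,centertags]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\def\mM{\mathcal{M}}
\def\mT{\mathcal{T}}
\def\mV{\mathcal{V}}
\def\mG{\mathcal{G}}
\def\mD{\mathcal{D}}
\def\mH{\mathcal{H}}
\def\bK{\mathbf{K}}
\def\bc{\mathbf{c}}
\def\R{\mathbf{R}}
\def\e{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Scalar curvature and $L^2$-Betti numbers]{Dirac operators on foliations: scalar curvature and $L^2$-Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $L^2$-Betti numbers of a closed aspherical Riemannian $n$-manifold are bounded by a dimensional constant times the integral of the $n/2$-th power of the negative part of the scalar curvature. The same bound follows for the Euler characteristic and the signature. We deduce this from an estimate for the kernel of the leafwise operator $d+d^*$ on a measured foliation with contractible leaves.
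\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}\label{s0}

Through the Lichnerowicz inequality $D^2\geq k/4$ \cite{L63}, the scalar curvature $k$ of a closed spin manifold controls the kernel of the Dirac operator $D$. Connes \cite{Co86} and Zhang \cite{Z12,Z17} carried the resulting vanishing theorems over to foliations. The Dirac type operator $d+d^*$ satisfies no such inequality, because its Weitzenb\"ock term involves the whole curvature tensor. We show that the scalar curvature still bounds its kernel along the leaves of a measured foliation, provided that the leaves are contractible.

Let $\mM$ be a foliation with $n$-dimensional leaves, an invariant transverse measure and a leafwise metric $g^F$ (see Section \ref{s1.1} for our conventions). Let $k^F$ be the leafwise scalar curvature, and put $k^F_-=\max(0,-k^F)$. Let $\Pi_d(x,y)$ be the kernel of the projection onto the square integrable harmonic $d$-forms of a leaf. Connes' Betti numbers \cite{Co79} are
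\[
\beta_d(\mM)=\int_\mM\tr\Pi_d(x,x)\,dv .
\]
Their sum is the von Neumann dimension of $\ker(d+d^*)$. Here is our main result.

\begin{thm}\label{t0.1}
For each $n\geq3$ there is a constant $C_n$ such that every measured foliation with uniformly contractible $n$-dimensional leaves satisfies
\begin{equation}\label{0.1}
\sum_{d=0}^n\beta_d(\mM)\leq C_n\int_\mM\left(k^F_-\right)^{n/2}dv .
\end{equation}
\end{thm}

This applies to any foliation of a closed manifold by contractible leaves, with any invariant transverse measure. It also applies to $(\widetilde M\times\Omega)/\pi_1(M)$, where $M$ is closed and aspherical and $\pi_1(M)$ acts freely on the probability space $\Omega$, preserving the measure. In that case the $\beta_d$ are Atiyah's $L^2$-Betti numbers $b_d^{(2)}(M)$ \cite{A76}.

\begin{cor}\label{t0.2}
Every closed aspherical Riemannian manifold $M$ of dimension $n\geq3$ satisfies
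\begin{equation}\label{0.2}
\sum_{d=0}^nb^{(2)}_d(M)\leq C_n\int_M\left(k^{TM}_-\right)^{n/2}dv .
\end{equation}
In particular, $b_d^{(2)}(M)\leq C_n\Vol(M)$ if $k^{TM}\geq-1$.
\end{cor}

The $L^2$-index theorem \cite{A76} and the solution of the Yamabe problem then give the following.

\begin{cor}\label{t0.3}
For such $M$, the right hand side of \eqref{0.2} bounds $|\chi(M)|$ and, if $M$ is oriented, $|{\rm Sign}(M)|$. If one of these numbers, or some $b_d^{(2)}(M)$, is nonzero, then the Yamabe invariant of $M$ is strictly negative.
\end{cor}

\begin{rem}
Asphericity is needed: connected sums of copies of $S^1\times S^{n-1}$ have positive scalar curvature and arbitrarily large $b_1^{(2)}$. Finite coverings of an even dimensional hyperbolic manifold show that the linear form of \eqref{0.2} is optimal.
\end{rem}

Gromov conjectured that the right hand side of \eqref{0.2} bounds the simplicial volume $\|M\|$ \cite{G86}. He also asked whether $\|M\|$ controls the $L^2$-Betti numbers of an aspherical manifold \cite{G93}. Corollary \ref{t0.2} is the estimate predicted by these two problems together. It is the third of the three conjectures on scalar curvature whose macroscopic analogues were proved by Braun and Sauer \cite{BS21}. Under a lower Ricci bound it is due to Sauer \cite{S09}, following a strategy of Gromov.

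The other two conjectures in \cite{BS21} are rational inessentiality under positive scalar curvature and the bound for $\|M\|$. They are the main theorems of the recent preprints \cite{O1,O2}; see also \cite{MWXYZ} for higher $\widehat A$-genera. These results do not give Corollary \ref{t0.2}. A real cycle of small $\ell^1$-norm may involve many simplices, whereas an estimate of Betti numbers has to count them. As far as we know, it is open whether $\|M\|=0$ forces $\chi(M)=0$ for aspherical $M$.

Our proof has three parts. First we deform the leafwise metric together with a partition of unity $\{\Phi_j^2\}$, so that a weighted scalar curvature pays for $E|d\Phi|^2$. A barrier in the deformation keeps $\Phi$ near one fixed simplicial complex while $E\to\infty$. At an almost minimizer of an entropy functional, most of the relevant part of $\mM$ is then immersed by $\sqrt E\,\Phi$ with small second fundamental form. Next, the Michael--Simon inequality shows that this part is not collapsed. After a random rounding of $\Phi$, it therefore occupies only a controlled number of $n$-simplices. Finally, if $\beta_d$ exceeded that number, harmonic forms would produce a nontrivial $n$-cocycle vanishing on all these simplices. A degree inequality rules this out.

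We borrow several ideas from \cite{O1,O2}: the use of iterated graphs, which goes back to Schoen and Yau \cite{SY81}; equation \eqref{2.3}; the combination of terms in \eqref{2.11}, which is modelled on Perelman's entropy \cite{P02}; and the estimation of degrees by ordered families of minimizing hypersurfaces. We treat singular sets by a conformal change in the spirit of \cite{BW,BZ}. Since we need these tools in other forms, we prove what we use. The new steps are the deformation of Section \ref{s2.2}, the analysis of almost minimizers in Section \ref{s2.3}, and the counting argument of Section \ref{s4}.

The plan is as follows. Section \ref{s1} contains the conventions and the local identities. Section \ref{s2} constructs the deformations, and Section \ref{s3} proves the degree inequality. Theorem \ref{t0.1} is proved in Section \ref{s4}. Appendix \ref{sA} solves the elliptic equations that we use.

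\section{Measured foliations and weighted scalar curvature}\label{s1}

We fix conventions in Section \ref{s1.1}, discuss the weighted scalar curvature in Section \ref{s1.2}, and compute its change under iterated graphs in Section \ref{s1.3}.

\subsection{Measured foliations}\label{s1.1}

A \emph{measured foliation} is a standard Borel space $\mM$ with a Borel equivalence relation whose classes, the leaves, are connected $n$-manifolds. It carries a Borel family $g^F$ of Riemannian metrics on the leaves, and an invariant transverse measure for which the total volume is finite (cf.\ \cite{Co79,MS88}). Except in Section \ref{s3}, the leaves are complete and have uniformly bounded geometry of all orders. They are \emph{uniformly contractible} if every ball of radius $R$ contracts in the concentric ball of some radius depending only on $R$. For a foliation of a closed manifold by contractible leaves, this follows from compactness. Passing to a double covering, we assume that the leaves are oriented.

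All differential operators act along the leaves, and all objects are Borel. An object is \emph{tame} if it is smooth along the leaves, and it and each of its derivatives are uniformly bounded. In Sections \ref{s1} and \ref{s2}, functions and metrics are tame, and metrics are uniformly equivalent to $g^F$. These bounds never enter our constants.

Integrals over $\mM$ include the transverse measure. By invariance of that measure, Stokes' formula holds. Sums over a Borel set $Y$ of points or simplices are also taken with respect to the transverse measure, and $\#Y=\sum_Y1$.

Fix a Borel set $\mT$ of \emph{labels} that meets each leaf in a maximal separated net, with spacing much smaller than the convexity radius. We will use that a Borel graph of bounded degree has a Borel colouring with finitely many colours \cite{KST}.

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $n$.

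\subsection{The weighted scalar curvature}\label{s1.2}

For a metric $g$ with scalar curvature $k(g)$ and a function $f$, set (cf.\ \cite{P02})
\[
S(g,f)=k(g)+2\Delta f-|df|^2,\qquad \Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle .
\]
Then
\begin{equation}\label{1.1}
S(g,f+h)=S(g,f)+2\Delta_fh-|dh|^2 .
\end{equation}

Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $A$, and weighted mean curvature $H=\tr A-\nu(f)$. The variation of $H$ under a normal speed $\ell$ is
\begin{equation}\label{1.2}
\dot H=-\Delta^\Sigma_f\ell-P\ell,\qquad P=|A|^2+({\rm Ric}+\nabla df)(\nu,\nu).
\end{equation}

\begin{lemma}\label{t1.1}
If $\ell>0$, then
\[
S(g|_\Sigma,f-\log\ell)=S(g,f)+|A|^2+H^2+|d\log\ell|^2+2\dot H/\ell .
\]
\end{lemma}

\begin{proof}
The Gauss equation gives $S(g|_\Sigma,f)=S(g,f)+H^2+|A|^2-2P$. Now apply \eqref{1.1} and \eqref{1.2}.
\end{proof}

A \emph{root partition} is a tame family $\Phi=(\Phi_j)_{j\in\mT}$ with $\sum_j\Phi_j^2=1$, where $\Phi_j$ is a function on the leaf of $j$, supported within a uniformly bounded distance of $j$. On each leaf we view $\Phi$ as a map to the unit sphere of $\ell^2$. For $E>0$, put
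\[
\mV_E(g,f,\Phi)=E^{-n/2}\int_\mM\exp\left(\tfrac12\left(E|d\Phi|^2-S(g,f)\right)\right)dv_g .
\]

\begin{lemma}\label{t1.2}
Let $g$, $f$, $\Phi$ and $E,\kappa>0$ be given.

{\rm(i)} There is $\bar f$ with $S(g,\bar f)=E|d\Phi|^2+2\bar f$. It satisfies $\mV_E(g,\bar f,\Phi)\leq\mV_E(g,f,\Phi)$ and
\begin{equation}\label{1.3}
\int_\mM\left(S(g,\bar f)-S(g,f)\right)e^{-\bar f}dv_g=\int_\mM|d(f-\bar f)|^2e^{-\bar f}dv_g .
\end{equation}

{\rm(ii)} If $V>\int_\mM(\kappa|d\Phi|^2-S(g,f))_+^{n/2}dv_g$, then there is a metric $\hat g$ with $k(\hat g)\geq\kappa|d\Phi|^2_{\hat g}-1$ and $\Vol(\hat g)\leq V$.
\end{lemma}

\begin{proof}
(i) For $u=e^{-\bar f/2}$ the equation reads $4\Delta u=u\,(k(g)-E|d\Phi|^2+4\log u)$, and Lemma \ref{tA.2} solves it. Formula \eqref{1.3} follows from \eqref{1.1}. Together with $e^x\geq1+x$, it gives the inequality for $\mV_E$.

(ii) For $\delta>0$, Lemma \ref{tA.2} gives a positive solution of
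\[
-\tfrac{4(n-1)}{n-2}\Delta u+\left(k(g)-\kappa|d\Phi|^2\right)u+u^{\frac{n+2}{n-2}}=\delta .
\]
The metric $\hat g=u^{4/(n-2)}g$ has the required curvature bound. Multiply the equation by $u$ and use $\int S(g,f)u^2\leq\int(4|du|^2+k(g)u^2)$. This gives
\[
\Vol(\hat g)=\int u^{\frac{2n}{n-2}}\leq\delta\int u+\int\left(\kappa|d\Phi|^2-S(g,f)\right)_+u^2 .
\]
For small $\delta$, H\"older's inequality yields $\Vol(\hat g)\leq V$.
\end{proof}

\subsection{Iterated graphs}\label{s1.3}

Let $z=(z_1,\dots,z_Q):\mM\to\R^Q$. Starting from $(g_0,f_0)=(g,f)$, define for $1\leq a\leq Q$
\[
W_a=\left(1+|dz_a|^2_{g_{a-1}}\right)^{1/2},\qquad g_a=g_{a-1}+dz_a\otimes dz_a,\qquad f_a=f_{a-1}+\log W_a .
\]
The measure $\mu=e^{-f_a}dv_{g_a}$ does not depend on $a$. Put
\[
X_a=\frac{\nabla^{g_{a-1}}z_a}{W_a},\qquad s_a=|X_a|_{g_{a-1}},\qquad A_a=\frac{\nabla^{g_{a-1}}dz_a}{W_a},\qquad H_a=\dv_\mu X_a .
\]
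The norm and trace of $A_a$ are taken in $g_a$. Write $(g',f')=(g_Q,f_Q)$, and let $b_1,\dots,b_n\in[0,1)$ be the eigenvalues of $g'-g$ with respect to $g'$. Direct computation gives
\begin{gather}
X_a(z_a)=s_a^2W_a\geq2\log W_a,\qquad X_a\otimes X_a=g_{a-1}^{-1}-g_a^{-1},\label{1.4}\\
H_a=\tr A_a-X_a(f_{a-1}),\qquad |d\log W_a|_{g_a}\leq s_aW_a|A_a|,\label{1.5}\\
\sum_ib_i=\sum_a|X_a|_g^2=|dz|^2_{g'}\leq\sum_as_a^2,\qquad 2(f'-f)=-\sum_i\log(1-b_i).\label{1.6}
\end{gather}

\begin{lemma}\label{t1.3}
One has
\begin{equation}\label{1.7}
S(g',f')-S(g,f)\geq\sum_a\left(H_a^2+2X_a(H_a)+|A_a|^2\right).
\end{equation}
Moreover, for every $u\in\R^Q$,
\begin{equation}\label{1.8}
|\nabla^{g'}dz|^2_{g'}\leq\sum_a|A_a|^2,\qquad \sum_a\Big(\sum_{e<a}u_eX_a(z_e)\Big)^2\leq4|u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Over a leaf $L$, the graph of $z_a$ in $(L,g_{a-1})\times\R$ has metric $g_a$. For the downward normal, its second fundamental form is $A_a$ and its weighted mean curvature is $H_a$. Downward translation has $\ell=1/W_a$ and $\dot H=X_a(H_a)/W_a$. So Lemma \ref{t1.1} gives \eqref{1.7}.

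The vectors $\nu_a=(X_a,X_a(z_1),\dots,X_a(z_{a-1}),-1/W_a,0,\dots,0)$ form an orthonormal frame of the normal bundle of the graph of $z$ in $(L,g)\times\R^Q$. The second fundamental form of this graph has components $\pm A_a$ in that frame, and its $\R^Q$-part is $\nabla^{g'}dz$. This proves the first inequality in \eqref{1.8}. The second follows from $\sum_a\langle\nu_a,(0,u)\rangle^2\leq|u|^2$.
\end{proof}

\section{Deformation of root partitions}\label{s2}

From now on we fix a number $V>\int_\mM(k^F_-)^{n/2}dv$. In Section \ref{s2.1} we make the scalar curvature dominate a fixed multiple of $|d\Phi|^2$. In Section \ref{s2.2} we let this multiple tend to infinity. In Section \ref{s2.3} we study the almost minimizers of $\mV_E$.

Both deformations use the following device. Given $g$, $\Phi$ and a large $R$, assign colours $a(j)\in\{1,\dots,Q\}$ to the labels, so that labels of equal colour are more than $2R$ apart for $g$. Choose cutoffs $\chi_j$ supported in $B(j,R)$, equal to one on $B(j,R/2)\supset{\rm supp}\,\Phi_j$, and with $|d\chi_j|\leq4/R$. Put
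\[
\phi_a=\sum_{a(j)=a}\Phi_j .
\]
Then $\phi:\mM\to\R^Q$ satisfies $|\phi|=1$ and $|d\phi|=|d\Phi|$.

\subsection{The first deformation}\label{s2.1}

In this subsection, $c$ and $C$ may also depend on $\kappa_0$.

\begin{prop}\label{t2.1}
For every $\kappa_0\geq1$ there are $g$ and $\Phi$ with $k(g)\geq\kappa_0|d\Phi|^2-1$ and $\Vol(g)\leq CV$.
\end{prop}

\begin{proof}
Take any root partition $\Phi$. For small $\kappa>0$, Lemma \ref{t1.2}(ii) gives a metric of volume at most $V$ with
\begin{equation}\label{2.1}
k(g)\geq\kappa|d\Phi|^2-1 .
\end{equation}
We show that whenever \eqref{2.1} holds with $\kappa\leq\kappa_0$, there are $g'$, $f'$, $\Phi'$ and $\kappa'=(1+c)\kappa$ with
\begin{equation}\label{2.2}
\int_\mM\left(\kappa'|d\Phi'|_{g'}^2-S(g',f')\right)_+^{n/2}dv_{g'}<e^{C\kappa}\Vol(g).
\end{equation}
The proposition then follows from Lemma \ref{t1.2}(ii) by iteration, since the values of $\kappa$ have bounded sum.

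\emph{The equation.} Put $f=0$, $N^2=\theta\kappa$ and $\tilde\phi_a^2=(1-\delta)\phi_a^2+\delta/Q$. Here $\theta=\theta(n,\kappa_0)$ and $\delta$ are small. We solve successively for $z_a=Ny_a>0$ the equations
\begin{equation}\label{2.3}
H_a=-\frac{t_a}2+\frac\kappa{2N}\left(y_a-\frac{\tilde\phi_a^2}{y_a}\right),\qquad t_a=\frac{s_a^2}{Ny_a}.
\end{equation}
Lemma \ref{tA.1} applies, with the constant barriers $y_a=\sqrt{\delta/Q}$ and $y_a=1$.

Let $e_a$ be a $g_a$-unit vector in the direction of $X_a$. Then $X_a(s_a^2)=2s_a^2A_a(e_a,e_a)$, so
\begin{align*}
2X_a(H_a)&=-2t_aA_a(e_a,e_a)+W_at_a^2+\frac1\theta\Big(1+\frac{\tilde\phi_a^2}{y_a^2}\Big)s_a^2W_a-\frac{2\kappa\tilde\phi_a}{Ny_a}X_a(\tilde\phi_a)\\
&\geq-2t_aA_a(e_a,e_a)+W_at_a^2+\theta^{-1}s_a^2W_a-\kappa|d\phi_a|_g^2 .
\end{align*}
View $H$ and $t$ as vectors in $\R^Q$, and set
\begin{gather*}
\Psi=|y|^2,\qquad \sigma=\sum_as_a^2,\qquad q=\sum_as_a^2(W_a-1),\qquad b=\sum_ib_i,\\
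\mD=\sum_a\left|A_a-t_ae_a^\flat\otimes e_a^\flat\right|^2,\qquad \alpha=\frac\sigma{2N\sqrt\Psi},\qquad \alpha'=\frac{\kappa(1-\Psi)}{2N\sqrt\Psi}.
\end{gather*}
Write $S'=S(g',f')$. By \eqref{1.7} and \eqref{2.1},
\begin{equation}\label{2.4}
S'+1\geq|H|^2+\mD+\sum_a(W_a-1)t_a^2+\frac{\sigma+q}\theta .
\end{equation}
By \eqref{2.3},
\begin{equation}\label{2.5}
\frac{\langle H,y\rangle}{|y|}=-(\alpha+\alpha'),\qquad \frac{\langle t-H,y\rangle}{|y|}=3\alpha+\alpha',\qquad 4\alpha\alpha'+\frac\sigma\theta=\frac\sigma{\theta\Psi}.
\end{equation}

\emph{A pointwise estimate.} Note that $b/\theta=\kappa|dy|^2_{g'}$. We claim that
\begin{equation}\label{2.6}
S'+1\geq(1+2c)\frac b{\theta\Psi}+f'+c\kappa\left(\Psi+\Psi^{-1}\right)-C\kappa .
\end{equation}

Suppose first that $f'\leq\delta_1$, where $\delta_1=\delta_1(n)$ is small. Then $W_a\leq2$ and $f'\leq\sigma\leq2\delta_1$. By \eqref{1.4}, $\sum_{a>e}X_a\otimes X_a\leq g_e^{-1}$. Hence the vector $(X_a(f_{a-1}))_a$ has norm at most
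\[
\sum_e|d\log W_e|_{g_e}\leq2\sqrt\sigma\left(\sqrt\mD+|t|\right).
\]
With \eqref{1.5} this gives $|t-H|^2\leq C\mD+C\delta_1|H|^2$. The form $(\alpha-\alpha')^2+c(3\alpha+\alpha')^2$ is positive definite. So for small $\delta_1$, \eqref{2.5} yields
\[
|H|^2+\mD\geq4\alpha\alpha'+c\left(\alpha^2+\alpha'^2\right).
\]
Moreover,
\[
\alpha^2+\alpha'^2+\frac\kappa{2\theta}=\frac{\sigma^2}{4\theta\kappa\Psi}+\frac\kappa{4\theta}\left(\Psi+\frac1\Psi\right)\geq\frac1{8\theta}\left(\sigma+\frac\sigma\Psi+\kappa\Psi+\frac\kappa\Psi\right).
\]
Since $b\leq\sigma$, \eqref{2.6} follows from \eqref{2.4} and \eqref{2.5} when $\theta$ is small.

Suppose next that $f'\geq\delta_1$. The Cauchy--Schwarz inequality gives
\[
\sum_a(W_a-1)t_a^2\geq\frac1{N^2\Psi}\Big(\sum_as_a^2\sqrt{W_a-1}\Big)^2\geq\frac{\min(q^2,1/2)}{\theta\kappa_0\Psi}.
\]
By \eqref{1.4} and \eqref{1.6}, $\sigma+q\geq2f'$ and $b\leq n(1-e^{-2f'/n})$. Hence $\sigma+q-b\geq c_1(1+\sigma+q)$ for some $c_1(n)>0$. Treating $q\leq c_1/2$ and $q>c_1/2$ separately, and using $b\leq\min(n,\sigma)$, we get
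\[
\sigma+\kappa_0^{-1}\min(q^2,1/2)\geq(1+2c)b+c(1+\sigma),
\]
with $c\leq1/4$ independent of $\theta$. Since $\alpha'\leq0$ when $\Psi\geq1$, we also have
\[
(\alpha-\alpha')^2\geq\frac c\theta\left(\sigma-\frac\sigma\Psi+\kappa(\Psi-2)\right).
\]
Insert these bounds and $|H|^2\geq4\alpha\alpha'+(\alpha-\alpha')^2$ in \eqref{2.4}. The result is
\[
\theta(S'+1)\geq\frac{(1+2c)b+c}\Psi+c\sigma+q+c\kappa(\Psi-2),
\]
which implies \eqref{2.6} for small $\theta$.

\emph{The new root partition.} Fix $\lambda>0$ with $2\lambda\sup|d\Phi|^2\leq c$. Let $\Phi'$ be the normalization of the vector $(\chi_j(y_{a(j)}^2+\lambda\Phi_j^2)^{1/2})_j$. With $\Psi'=\sum_j\chi_j^2y^2_{a(j)}$ we have
\[
|d\Phi'|^2_{g'}\leq\frac{\left(|dy|_{g'}+4\sqrt\Psi/R\right)^2+\lambda|d\Phi|_g^2}{\Psi'+\lambda},\qquad |dy|_{g'}^2\leq\frac n{N^2}.
\]
Let $R$ be large. On the set $\{\Psi-\Psi'\leq\lambda\}$, \eqref{2.6} gives $\kappa'|d\Phi'|^2-S'\leq1+C\kappa-f'$. Everywhere it gives $\kappa'|d\Phi'|^2-S'\leq C'-f'$, with $C'$ independent of $R$ and $\delta$. Now $dv_{g'}=e^{f'}dv_g$ and $(1+x-f')_+^{n/2}e^{f'}\leq e^{nx/2}$. So \eqref{2.2} follows once we know that $\int(\Psi-\Psi')dv_g\to0$ as $R\to\infty$ and $\delta\to0$.

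To see this, multiply \eqref{2.3} by $2N\zeta y_a$, where $\zeta\geq0$, and integrate against $\mu=dv_g$. We obtain
\[
\int\zeta\left(\kappa y_a^2+s_a^2\right)\leq\kappa\int\zeta\tilde\phi_a^2+2N\int y_as_a|d\zeta|_g .
\]
Taking $\zeta=1$ and summing over $a$ gives $\int(\kappa\Psi+\sigma)\leq\kappa\Vol(g)$. Taking $\zeta=1-\sum_{a(j)=a}\chi_j^2$ then gives $\int(\Psi-\Psi')\leq(\delta+C/R)\Vol(g)$.
\end{proof}

\subsection{A deformation with small displacement}\label{s2.2}

\begin{prop}\label{t2.2}
There is $C_0=C_0(n)$ with the following property. Let $g$, $f$, $\Phi$, $E>0$ and $0<\e,r\leq1/100$ satisfy
\begin{equation}\label{2.9}
Er^2\geq C_0,\qquad C_0\,\e|d\Phi|^2\leq r^2 .
\end{equation}
For large $R$, there are $y:\mM\to\R^Q$ with $|y-\phi|\leq r$ and a root partition $\Phi'$ with $|\Phi'-\Phi|\leq2r$, for which the following holds. Let $(g',f')$ be obtained from $z=\sqrt{\e E}\,y$, and put $I'=\max(|dy|^2_{g'},|d\Phi'|^2_{g'})$. Then
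\begin{equation}\label{2.10}
I'\leq\frac{2n}{\e E}
\end{equation}
and
\begin{multline}\label{2.11}
S(g',f')-(1+\e)EI'-2f'+n\log(1+\e)\\
\geq S(g,f)-E|d\Phi|^2-2f+\mG-C\e\left(\e+E^{-1}\right),
\end{multline}
where $4\mG=\sum_a(H_a^2+|A_a|^2)+\e^{-1}\sum_i(b_i-\e)^2$.
\end{prop}

\begin{proof}
Put $N^2=\e E$, $I=|d\Phi|^2$, $u=y-\phi$ and $\rho_a=r^{-2}\sum_{e\leq a}u_e^2$. We solve successively
\begin{equation}\label{2.12}
H_a=\frac EN\,\frac{u_a}{(1-\rho_a)^2},\qquad\sup\rho_a<1 .
\end{equation}
Lemma \ref{tA.1} applies, with the barriers $u_a=\pm r(1-\rho_{a-1}-\delta)^{1/2}$ for small $\delta$. With $\rho=\rho_Q$,
\begin{equation}\label{2.13}
|H|^2\geq\frac{Er^2}\e\int_0^\rho\frac{dx}{(1-x)^4}\geq\frac{Er^2}\e\,\frac\rho{(1-\rho)^2}\geq\frac E\e|u|^2 .
\end{equation}

Differentiating \eqref{2.12}, we have
\begin{equation}\label{2.14}
2X_a(H_a)=\frac{2E}NX_a(u_a)+\frac{2E}N\left(\frac1{(1-\rho_a)^2}-1\right)X_a(u_a)+\frac{4H_aX_a(\rho_a)}{1-\rho_a}.
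\end{equation}
By \eqref{1.4} and \eqref{1.6}, the sum over $a$ of the first terms is at least
\[
\frac4\e(f'-f)-EI-\frac1\e\sum_ib_i .
\]
Since $X_a(u_a)\geq s_a^2/N-s_a|d\phi_a|_g\geq-N|d\phi_a|_g^2/4$, the sum of the second terms is at least $-\rho(1-\rho)^{-2}EI$. For the third terms, write
\[
\frac{r^2}2X_a(\rho_a)=u_aX_a(y_a)+\pi_a,\qquad \pi_a=\sum_{e<a}u_eX_a(y_e)-\sum_{e\leq a}u_eX_a(\phi_e).
\]
Here $H_au_aX_a(y_a)\geq0$. By \eqref{1.6} and \eqref{1.8}, $\sum_a\pi_a^2\leq C|u|^2(N^{-2}+I)$. So the third terms add up to at least
\[
-\frac14|H|^2-\frac{C\rho}{r^2(1-\rho)^2}\left(\frac1{\e E}+I\right).
\]
By \eqref{2.9} and \eqref{2.13}, the second and third terms of \eqref{2.14} together contribute at least $-|H|^2/2$ if $C_0$ is large.

For $0\leq b<1$ one has
\[
-\left(\frac2\e-1\right)\log(1-b)-\frac{2+\e}\e\,b+\log(1+\e)\geq\frac{(b-\e)^2}{2\e}-2\e^2 ,
\]
because $-\log(1-b)\geq b+b^2/2$. Also $E|dy|^2_{g'}=\e^{-1}\sum_ib_i$. Hence \eqref{1.6} and \eqref{1.7} give \eqref{2.11}, with $|dy|^2_{g'}$ in place of $I'$ and $2\mG$ in place of $\mG$.

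Let $\Phi'$ be the normalization of $\hat y=(\chi_jy_{a(j)})_j$. Since $|\hat y-\Phi|\leq|u|$, we have $|\Phi'-\Phi|\leq2r$ and $|d\Phi'|_{g'}\leq(|dy|_{g'}+8/R)/(1-|u|)$. For large $R$ this gives \eqref{2.10}, and
\[
(1+\e)E\left(I'-|dy|_{g'}^2\right)\leq\frac{4|u|}\e\sum_ib_i+\e^2\leq\frac{|H|^2}4+\frac C{\e E}\sum_ib_i^2+\e^2 .
\]
As $E\geq C_0$, the right hand side is at most $\mG+C\e(\e+E^{-1})$.
\end{proof}

Since $dv_{g'}=e^{f'-f}dv_g$, \eqref{2.11} implies
\begin{equation}\label{2.15}
\mV_{(1+\e)E}(g',f',\Phi')\leq e^{C\e(\e+1/E)}\,\mV_E(g,f,\Phi).
\end{equation}

\begin{prop}\label{t2.3}
There is a root partition $\Phi_*$ such that
\[
m(r):=\liminf_{E\to\infty}\ \inf\left\{\mV_E(g,f,\Phi):\ |\Phi-\Phi_*|\leq r,\ \ |d\Phi|_g^2\leq E^{-1/2}\right\}
\]
satisfies $m(1/100)\leq CV$.
\end{prop}

\begin{proof}
Let $l_0=l_0(n)$ be a large integer. We start from Proposition \ref{t2.1}, with $\kappa_0=l_0^4$ and $f=0$. Then we apply Proposition \ref{t2.2} repeatedly, replacing $E$ by $(1+\e)E$ each time.

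In a first phase, take $r=1/100$ and $\e=2^{-i}/l_0$ for $i=i_0,i_0-1,\dots,0$. Here $i_0$ is so large that \eqref{2.9} holds at the first step. The initial $E\in[l_0^4/2,l_0^4]$ is chosen so that this phase ends at $E=l_0^4$. Initially $\mV_E\leq CV$. Let $\Phi_*$ be the root partition at the end of the first phase.

In a second phase, pass from $E=l^4$ to $E=(l+1)^4$ with $r=l^{-3/2}$, for $l\geq l_0$.

In both phases, $\e$ grows by a factor at most $5$ from one step to the next, and $Er^2\geq l_0$. So \eqref{2.10} gives \eqref{2.9} for the next step. The total displacement in the second phase is at most $2\sum_{l\geq l_0}l^{-3/2}\leq1/100$, and $|d\Phi|^2\leq Cl^{-3}$ at $E=l^4$. The sum of the numbers $\e(\e+1/E)$ is at most $C$, so \eqref{2.15} completes the proof.
\end{proof}

We now fix $\Phi_*$, and $R_*\geq1$ such that $\Phi_{*j}$ is supported within $g^F$-distance $R_*$ of $j$. Constants denoted by $C_*$ may depend on $\mM$, $V$ and $R_*$.

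\subsection{Almost minimizers}\label{s2.3}

\begin{prop}\label{t2.4}
For every small $\e>0$ there are arbitrarily large $E$ for which the following data exist: a metric $g$, a function $f$, a map $y:\mM\to\R^Q$, a function $\zeta:\mM\to[0,1]$, and a partition of unity $p=(p_j)_{j\in\mT}$. With $\mu=e^{-f}dv_g$, they have these properties.
\begin{enumerate}
\item[(i)] $p_j$ is supported within $g^F$-distance $3R_*$ of $j$, and
\[
\sum_j|dp_j|\leq C|dy|,\qquad|\nabla dp_j|\leq C_*\left(|\nabla dy|+|dy|^2\right).
\]
\item[(ii)] $E|dy|^2\leq n/\e$ and $S(g,f)\geq E|dy|^2+2f-1$.
\item[(iii)] $\mu(\mM)\leq CVE^{n/2}$ and $\mu\{f\leq2,\ \zeta<1\}\leq C\e VE^{n/2}$.
\item[(iv)] On the support of $\zeta$, one has $f\leq3$, and $\sqrt E\,y$ is an immersion whose induced metric lies between $g/2$ and $2g$. Moreover,
\[
\int_{\{\zeta>0\}}\left(|d\zeta|+\sqrt E\,|\nabla dy|\right)dv_g\leq C\sqrt\e\,VE^{n/2}.
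\]
\end{enumerate}
\end{prop}

\begin{proof}
The function $m$ is monotone. So there are $1/100<r<r'<1/50$ with $m(r)\leq m(r')+\e^2V$. Choose a large $E\geq1/\e$ and a triple $(g,f,\Phi)$, admissible for $r$, with $\mV_E\leq m(r)+\e^2V$. By Lemma \ref{t1.2}(i) we may assume $S(g,f)=E|d\Phi|^2+2f$. Then $\mu(\mM)=E^{n/2}\mV_E\leq CVE^{n/2}$.

Apply Proposition \ref{t2.2} with this $\e$ and with radius $(r'-r)/2$. We prove the statement for the resulting $(g',f')$ and $y$. Property (ii) follows from \eqref{1.6} and \eqref{2.11}.

Let $\bar f$ be given by Lemma \ref{t1.2}(i) for $g'$, $\Phi'$ and $E'=(1+\e)E$. Define $v>0$ by $e^{-\bar f}=(1+\e)^{n/2}v^2e^{-f'}$. For large $E$, the triple $(g',\bar f,\Phi')$ is admissible for $r'$, and its $\mV_{E'}$ is at least $m(r')-\e^2V$. With \eqref{2.15} this gives
\[
\mu(\mM)-3\e^2VE^{n/2}\leq\int v^2d\mu\leq CVE^{n/2}.
\]
By \eqref{2.11}, $S(g',\bar f)-S(g',f')\leq-2\log v^2-\mG+C\e^2$. Inserting this in \eqref{1.3}, we obtain
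\begin{equation}\label{2.16}
\int_\mM\left(4|dv|^2+\mG v^2+2\left(v^2\log v^2-v^2+1\right)\right)d\mu\leq C\e^2VE^{n/2}.
\end{equation}

Let $h$ be the tensor induced by $\sqrt E\,y$. Its eigenvalues for $g'$ are $b_i/\e$. By the definition of $\mG$ and \eqref{1.8},
\begin{equation}\label{2.17}
|h-g'|^2+E|\nabla dy|^2\leq C\mG/\e .
\end{equation}
Where $|h-g'|\leq1/2$, all the metrics $g_a$ agree up to a factor $2$, and $\sum_as_a^2\leq C\e$. There \eqref{1.5} gives $\sum_aX_a(f_{a-1})^2\leq C\mG$ and $|d(f'-f_{a-1})|^2\leq C\e\mG$. Since $\sum_aX_a\otimes X_a\geq\frac\e2g^{-1}$, it follows that
\begin{equation}\label{2.18}
|df'|^2\leq C\mG/\e\qquad\text{where }|h-g'|\leq1/2 .
\end{equation}

Let $\zeta$ be a product of three fixed cutoff functions of $|h-g'|^2$, $f'$ and $v$. We take $\zeta=1$ where $|h-g'|\leq1/4$, $f'\leq2$ and $v\geq3/4$. We take it supported where $|h-g'|\leq1/2$, $f'\leq3$ and $v\geq1/2$. On this support, $dv_{g'}\leq e^3d\mu$ and $|\nabla h|\leq C\sqrt E|\nabla dy|$. So (iii) and (iv) follow from \eqref{2.16}--\eqref{2.18}, by the inequalities of Chebyshev and Cauchy--Schwarz.

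It remains to construct $p$. The vector $\hat y=(\chi_jy_{a(j)})_j$ is within $1/10$ of $\Phi_*$. Let $\psi$ be a cutoff function equal to $0$ on $[0,1/4]$ and to $1$ on $[1/2,\infty)$. With $g^F$-distances, put
\[
\psi_j=\psi\Big(\sum_{d(i,j)\leq2R_*}\hat y_i^2\Big),\qquad p_j=\frac{\psi_j\hat y_j^2}{\sum_i\psi_i\hat y_i^2}.
\]
Then $\psi_j(x)=1$ if $d(x,j)\leq R_*$, and $\psi_j(x)=0$ if $d(x,j)>3R_*$. The denominator is at least $1/2$, and $|d\psi_j|\leq C|dy|$. Near $x$, only labels within distance $6R_*$ of $x$ enter these formulas, and for them $\chi_i=1$ if $R$ is large. This gives (i).
\end{proof}

\section{A degree inequality}\label{s3}

We state the inequality in Section \ref{s3.1}. The slices are constructed in Section \ref{s3.2}, their singular sets are removed in Section \ref{s3.3}, and the proof ends in Section \ref{s3.4}. In this section only, $c$ and $C$ may depend on all the given data.

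\subsection{Bands}\label{s3.1}

A \emph{band} of dimension $m$ is a measured foliation with oriented, possibly incomplete, $m$-dimensional leaves. It carries a metric $g$, functions $f$ and $\eta>0$, and a map $G$ to $\R^m$. With $O=\{|G|_\infty<10\}$, we require two conditions.
\begin{itemize}
\item Each point of $O$ is the centre of a coordinate ball of fixed radius, on which $g$, $g^{-1}$, $df$, $G$, $\log\eta$ and all their derivatives are uniformly bounded.
\item The function $f$ is bounded above on $O$, and $\int_Oe^{-f}dv<\infty$.
\end{itemize}
Set $\deg G=\int G^*\omega$, where $\omega$ is an $m$-form of integral one supported in $(-1,1)^m$. By Stokes' formula, it does not depend on $\omega$.

\begin{prop}\label{t3.1}
Put $K_m=10^{m+1}$. If $K_m|dG|\leq\eta$ on $O$, then
\[
|\deg G|\leq\int_O\eta^{-m}\,U_+^m\,dv,\qquad U=K_m\eta|dG|+2|d\log\eta|^2-S(g,f).
\]
\end{prop}

We argue by induction on $m$. Write $G=(h,G')$, with $h$ real valued.

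\subsection{An ordered family of slices}\label{s3.2}

For small $\delta>0$, choose a smooth odd function $\varphi$ with bounded derivative, such that $\varphi=\tan$ on $[0,\pi/2-\delta]$ and $1\leq\varphi'\leq1+\varphi^2$. Let $B$ be a primitive of $\varphi$. The functional
\[
\int_Oe^{-f}|Du|+\int_O\eta\,B(u-h)\,e^{-f}dv
\]
is convex, coercive and lower semicontinuous on $L^2(O,e^{-f}dv)$. So it has a minimizer $u$, which is a local minimizer on almost every leaf. By the coarea formula (cf.\ \cite{CCN}), each set $\Omega_t=\{u<t\}$ locally minimizes
\[
\int_{\partial\Omega}e^{-f}-\int_\Omega\eta\,\varphi(t-h)\,e^{-f}.
\]
We work in $\{|G|_\infty<9\}$. There $\Sigma_t=\partial\Omega_t$ is smooth outside a closed set of Hausdorff dimension at most $m-8$, and the usual compactness and $\e$-regularity theorems hold (cf.\ \cite{Ma12}). The weighted mean curvature of $\Sigma_t$ is $H=\eta\varphi(t-h)$.

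Suppose that $t-h(x)>\pi/2$. On the ball about $x$ of radius $r=5m\delta/\eta(x)$ we have $\eta\varphi(t-h)>2m/r$. The radial field of length ${\rm dist}(x,\cdot)/r$ has weighted divergence at most $2m/r$ there. By minimality, the ball lies in $\Omega_t$. The case $t-h(x)<-\pi/2$ is symmetric. Hence $|u-h|\leq\pi/2$.

Take $\omega=\gamma(t)dt\wedge\omega'$ with $0\leq\gamma\leq1$ and $\int\gamma=1$, and let $\Gamma'=\gamma$. Stokes' formula for $(\Gamma(h)-\Gamma(u))\,G'^*\omega'$ gives
\begin{equation}\label{3.1}
\deg G=\int_{-1}^1\gamma(t)\int_{\Sigma_t}G'^*\omega'\,dt .
\end{equation}

\begin{lemma}\label{t3.2}
For almost every $t$, the regular part of $\Sigma_t$ carries a smooth function $\ell>0$ for which \eqref{1.2} equals $\ell\,\nu(\eta\varphi(t-h))+\eta\varphi'(t-h)$. For Borel $\psi\geq0$,
\begin{equation}\label{3.2}
\int\!\!\int_{\Sigma_t}\psi\,\ell\,dA\,dt\leq\int_O\psi\,dv .
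\end{equation}
\end{lemma}

\begin{proof}
On a given leaf, $t\mapsto\Omega_t$ is continuous in $L^1_{\rm loc}$ outside a countable set. By $\e$-regularity, the regular points for the remaining $t$ are covered by countably many boxes of the following kind: for $t$ in an interval, $\Sigma_t$ is a graph $x_m=\gamma_t(x')$ in the box, with uniform bounds, and $\gamma_t$ is nondecreasing in $t$.

The difference quotients of $\gamma_t$ are nonnegative, and they solve linear elliptic equations with bounded coefficients and bounded right hand sides. For almost every $t$ they converge almost everywhere. By the Harnack and Schauder estimates they converge smoothly. The limiting normal speed $\ell\geq0$ solves the stated equation, and $\ell>0$ because $\eta\varphi'>0$.

Regular parts of different slices are disjoint, since $H$ is strictly increasing in $t$. So \eqref{3.2} follows from the inequality $\int\psi(\gamma_t)\,\partial_t\gamma_t\,dt\leq\int\psi\,dx_m$ for monotone functions.
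\end{proof}

Since $\varphi'\leq1+\varphi^2$ and $4|dh|\leq\eta$, we have
\[
H^2+2\nu\left(\eta\varphi(t-h)\right)\geq-2\nu(\log\eta)^2-2\eta|dh| .
\]
Lemma \ref{t1.1} therefore gives
\begin{equation}\label{3.3}
S(g|_{\Sigma_t},f-\log\ell)\geq S(g,f)+|d\log\ell|^2+\frac{2\eta}\ell-2\nu(\log\eta)^2-2\eta|dh| .
\end{equation}
If $m=1$, the left hand side is zero. Then $1\leq\ell\,U_+/\eta$ on $\Sigma_t$, and Proposition \ref{t3.1} follows from \eqref{3.1} and \eqref{3.2}. From now on, let $l=m-1\geq1$.

\subsection{Removal of the singular set}\label{s3.3}

Let $\varrho(x)$ be the supremum of the radii $r$, below a small fixed bound, such that $\Sigma_t\cap B(x,r)$ is smooth with $|A|\leq1/r$. This function is $1$-Lipschitz. If $l\leq6$, then $\varrho\geq c$ by compactness; in that case put $v=w=1$ and $\widetilde G=2G'$, and go to Section \ref{s3.4}.

Assume $l\geq7$, and put $l'=l-13/2$. For $r\leq R\leq c$,
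\begin{equation}\label{3.4}
\{\varrho\leq r\}\cap B(x,R)\ \text{ is covered by }C(R/r)^{l'}\text{ balls of radius }r
\end{equation}
(cf.\ \cite{CN13}). Indeed, the singular set of a minimizing boundary in $\R^m$ has zero $l'$-dimensional measure. By compactness and $\e$-regularity, there is therefore $\theta>0$ such that $\{\varrho\leq\theta R\}\cap B(x,R)$ is covered by balls of radii $R_i\in[\theta R,R/2]$ with $\sum R_i^{l'}\leq R^{l'}$. Iterating until all radii are below $r/\theta$ proves \eqref{3.4}.

For $2^{-i}\leq c$, let $N_i$ be a maximal $2^{-i}$-separated subset of $\{\varrho\leq2^{-i}\}\cap\{|G|_\infty<8\}$. Let $d_x$ be the distance from $x$, and let $\chi$ be a cutoff at a small fixed radius. Put
\[
v_0=\sum_i\sum_{x\in N_i}2^{-i(l-6)}\left(d_x^2+4^{-i}\right)^{-(l-3)/2}\chi(d_x).
\]
On the regular part of $\Sigma_t\cap\{|G|_\infty<7\}$ we have
\begin{equation}\label{3.5}
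c\varrho^{-3}-C\leq v_0\leq C\varrho^{-3},\qquad|dv_0|\leq C\varrho^{-4},\qquad-\Delta v_0\geq c\varrho^{-5}-C\varrho^{-4}.
\end{equation}
To check this, sum over dyadic annuli using \eqref{3.4}. The scale $i$ contributes at most $C2^{3i}$ to $v_0$ if $2^{-i}\geq\varrho/2$, and at most $C2^{-i/2}\varrho^{-7/2}$ otherwise. The gradient is treated in the same way. Since $\Delta d_x^2=2l+O(d_x)$ on $\Sigma_t$, the function $\psi=d_x^2+4^{-i}$ satisfies
\[
-\Delta\psi^{-(l-3)/2}\geq(l-3)\psi^{-(l-1)/2}-C\psi^{-(l-2)/2}.
\]
The lower bounds in \eqref{3.5} come from a single term with $2^{-i}$ comparable to $\varrho$ and $d_x\leq2^{-i}$.

Let $\e>0$ be small. The constants below do not depend on it. Put $v=1+\e^3v_0$ and $w=v^{1/3}$. On $\{w\geq2\}$, the function $w$ is comparable to $\e/\varrho$, and $|d\log w|\leq C/\varrho$.

We next find $\delta'>0$ and, for each $t$, a map $G''$ with $|G''-G'|+|dG''-dG'|\leq\e$ and $|G''|_\infty\geq\delta'$ on $\{\varrho\leq\delta'\}$. Cover $\{|G|_\infty<7\}$ by finitely many families of small balls of fixed radius, the doubled balls in each family being disjoint. Treat the families one after another. In each ball, add to the map a constant vector times a cutoff. By \eqref{3.4}, the vectors for which the required bound fails on that ball form a set of measure at most $C\delta'^{\,l-l'}$. So we can choose a good vector, small enough to preserve half of the earlier bound, after decreasing $\delta'$.

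Choose a nondecreasing function $\lambda(w)$ with $w\lambda'\leq\e^2\lambda$, equal to $2$ for $w\leq2$ and to $20/\delta'$ for large $w$. Set $\widetilde G=\lambda(w)G''$.

\subsection{Proof of Proposition \ref{t3.1}}\label{s3.4}

Equip the regular parts of the $\Sigma_t$ with the measure $\gamma(t)dt$, the induced metric, the map $\widetilde G$, and
\[
\tilde f=f-\log\ell-\tfrac12\log v,\qquad\tilde\eta=\eta w .
\]
On $\{|\widetilde G|_\infty<10\}$, the function $\varrho$ has a positive lower bound. By the equation for $\ell$ and Harnack's inequality, $\ell$ has a positive lower bound there, and $d\log\ell$ is bounded with all its derivatives. In view of \eqref{3.2}, we obtain a band of dimension $l$.

Its degree is $\deg G$. This follows from \eqref{3.1} and Stokes' formula for the currents $\Sigma_t$, applied to the linear homotopies from $G'$ to $G''$ and from $G''$ to $\widetilde G$. Note that $\lambda(w)$ is constant near the singular set.

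On $\{|\widetilde G|_\infty<10\}$ we have $|d\widetilde G|\leq w(2|dG|+C\e)$. So $K_l|d\widetilde G|\leq\tilde\eta$ for small $\e$. Furthermore,
\[
\tilde\eta|d\widetilde G|\leq4\eta|dG|+C\e\ \text{ on }\{w\leq2\},\qquad\tilde\eta|d\widetilde G|\leq C\e^2\varrho^{-2}\ \text{ on }\{w\geq2\}.
\]
Let $\xi=\frac12d\log v$. By \eqref{1.1},
\[
S(g|_{\Sigma_t},\tilde f)-S(g|_{\Sigma_t},f-\log\ell)+|d\log\ell|^2\geq-\frac{\Delta v}v+2|\xi|^2-C|\xi| .
\]
Along $\Sigma_t$ we also have $2|d\log\tilde\eta|^2\leq2|d\log\eta|^2+|\xi|^2+C|\xi|$. By \eqref{3.5}, the quantity $-\Delta v/v-C|\xi|$ is at least $-C\e^3$ everywhere, and at least $c\varrho^{-2}$ on $\{w\geq2\}$. Since $4K_l+2\leq K_m$, these bounds and \eqref{3.3} show that the function $\widetilde U$ of the new band satisfies
\[
\widetilde U\leq U+C\e-2\eta/\ell .
\]
Hence $\tilde\eta^{-l}\widetilde U_+^l\leq\ell\,\eta^{-m}(U+C\e)_+^m$. The induction hypothesis and \eqref{3.2} give
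\[
|\deg G|\leq\int_O\eta^{-m}(U+C\e)_+^m\,dv .
\]
Letting $\e\to0$ proves Proposition \ref{t3.1}. \qed

\section{Heavy simplices and harmonic forms}\label{s4}

We now assume that the leaves are uniformly contractible, and we fix a degree $d$. In Section \ref{s4.1} we build cocycles from harmonic forms. In Section \ref{s4.2} we round the partition of unity of Proposition \ref{t2.4}. In Section \ref{s4.3} we count the simplices that it occupies. Theorem \ref{t0.1} is proved in Section \ref{s4.4}.

\subsection{Cocycles on a Rips complex}\label{s4.1}

In this subsection we use the metric $g^F$. Fix a Borel linear order on $\mT$. Let $\bK$ be the complex whose simplices are the sets of labels that lie in one leaf and have diameter at most $7R_*$. Its dimension, its local complexity and the number $\#\{n\text{-simplices}\}$ are at most $C_*$.

Call a leafwise Lipschitz map $\mM\to\bK$ \emph{local} if the image of each $x$ involves only labels within $3R_*$ of $x$. Any two local maps are linearly homotopic. In a simplex of dimension greater than $n$, the image of a local map misses a ball of definite size. Successive radial projections therefore give a local map $p_0$ into the $n$-skeleton. For an $n$-cochain $\bc$, set
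\[
\langle\bc\rangle=\sum_J\deg_J(p_0)\,\bc(J),\qquad\text{so that}\quad|\langle\bc\rangle|\leq C_*\sup|\bc| .
\]

\begin{lemma}\label{t4.1}
Let $\mH$ be a Borel set of $n$-simplices, and let $D\geq1$. There is an integral $n$-cocycle $\bc$ on $\bK$ such that $|\bc|\leq C_*D$ everywhere, $|\bc|\leq C_*$ on $\mH$, and
\[
\langle\bc\rangle\geq D\left(\beta_d(\mM)-\#\mH\right)-C_* .
\]
\end{lemma}

\begin{proof}
By uniform contractibility and bounded geometry, the inclusion of the labels extends to a leafwise Lipschitz map $\iota$ from any fixed Rips complex to $\mM$. On small simplices we define $\iota$ by geodesic coning. Comparing $p_0$ with a fine partition of unity, we see that $\iota p_0$ is Lipschitz homotopic to the identity.

On each leaf $L$, let $\mathcal E$ be the space of square integrable harmonic $d$-forms whose integral over $\iota(J')$ vanishes whenever $J'$ is the front $d$-face of a simplex of $\mH$. This is the kernel of a bounded operator with values in $\ell^2(\mH)$. So its von Neumann dimension satisfies $\dim\mathcal E\geq\beta_d-\#\mH$.

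For an orthonormal basis $(\alpha_i)$ of $\mathcal E$, consider the $n$-form $\varpi=\sum_i\alpha_i(x)\wedge*\alpha_i(x')$ on $L\times L$. It is closed, and bounded by $C_*$ by elliptic estimates. Its restriction to the diagonal has integral $\dim\mathcal E$ over $\mM$.

Let $\psi$ be the Alexander--Whitney diagonal approximation, which is piecewise linear on simplices, followed by $\iota\times\iota$. Then $\bc_0(J)=\int_J\psi^*\varpi$ is a cocycle bounded by $C_*$. It vanishes on $\mH$, because $\varpi$ has bidegree $(d,n-d)$. Since $\psi p_0$ is Lipschitz homotopic to the diagonal, Stokes' formula gives $\langle\bc_0\rangle=\dim\mathcal E$.

It remains to round $D\bc_0$. A simplicial approximation of $p_0\iota$ on a fixed subdivision of $\bK$ gives an integral chain map $P$. This map vanishes in degree $n+1$. In a larger Rips complex, on which $\bc_0$ is still defined, coning gives an integral chain homotopy $Z$ with ${\rm id}-P=\partial Z+Z\partial$. Both $P$ and $Z$ are bounded by $C_*$. Thus
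\[
\bc=P^*\lfloor D\bc_0\rfloor+\partial^*\lfloor DZ^*\bc_0\rfloor
\]
is an integral cocycle with $|\bc-D\bc_0|\leq C_*$.
\end{proof}

Let $n'$ be the odd one of the numbers $n$ and $n+1$. Let $\mathbf T$ be a point if $n'=n$, and the circle $\R/\mathbf Z$ otherwise.

\begin{lemma}\label{t4.2}
For each $D$ there are an integer $m_D\geq1$ and a constant $\Lambda_D$ with the following property. For any integral $n$-cocycle $\bc$ with $|\bc|\leq C_*D$, there is a $\Lambda_D$-Lipschitz map
\[
G_0:\bK\times\mathbf T\to S^{n'}=\R^{n'}\cup\{\infty\},
\]
smooth over each simplex and equal to $\infty$ over the $(n-1)$-skeleton. Over an $n$-simplex $J$ it has degree $m_D\bc(J)$, and Lipschitz constant at most
\[
\Lambda_J=C\big(m_D(1+|\bc(J)|)\big)^{1/n'}\leq\Lambda_D .
\]
\end{lemma}

\begin{proof}
Form a finite $\Delta$-complex whose $i$-simplices, for $i\leq\dim\bK$, are the integral $n$-cocycles bounded by $C_*D$ on the standard $i$-simplex. It has a tautological cocycle, and $\bc$ is the pullback of this cocycle under a simplicial map from $\bK$. Collapse the $(n-1)$-skeleton of this complex, and suspend once if $n$ is even.

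By Serre \cite{Se53}, every odd degree cohomology class of a finite complex has a positive multiple that is induced by a map to a sphere. Here there are no coboundaries in degree $n'$. So this map has the required degree on each $n'$-cell. By homotopy extension, we may prescribe it on these cells. A degree $k$ is realized with Lipschitz constant $C|k|^{1/n'}$, using $|k|$ disjoint small cubes. Finally, we smooth the map over the higher simplices.
\end{proof}

\subsection{Rounding by exponential clocks}\label{s4.2}

We take the data of Proposition \ref{t2.4}, and use the metric $g$ from now on. Put
\[
T=\e^{-1/3},\qquad\tau=TE^{-1/2}.
\]
We round $p$ by the method of exponential clocks (cf.\ \cite{BNS}).

Attach to the labels independent standard exponential variables $\xi_j$, conditioned to lie in a compact interval of $(0,\infty)$. We choose the interval so large that the conditioning has probability at least $1/2$ for the labels of any one simplex of $\bK$. We replace $\mM$ by the measured foliation of pairs consisting of a point and such a family on its leaf. This changes neither $\beta_d$ nor the constants above. Integrals over $\mM$ now include the expectation.

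Put $Y_j=\log(p_j/\xi_j)$ and $Y=\max_jY_j$. There is $p_*\geq1/C_*$ such that $Y_j\geq Y-1$ implies $p_j\geq p_*$.

\begin{lemma}\label{t4.3}
Fix a point, and numbers $1\leq w_j\leq1/(100\tau)$ that do not depend on the clocks. For $k\leq n+1$, the expected number of sets $J$ of $k+1$ labels such that
\[
Y_i-Y_j\leq2\tau(w_i+w_j)\qquad\text{for all }j\in J\text{ and all }i
\]
is at most $C\big(\tau\sum_jp_jw_j\big)^k$.
\end{lemma}

\begin{proof}
At the cost of a factor $2$, we drop the conditioning. Then the $e^{-Y_j}$ are independent exponential variables with rates $p_j$. Let $j_0\in J$ have the least $w_j$, and put $t=e^{-Y_{j_0}}$. The condition forces $e^{-Y_i}\geq t/2$ for all $i$. For $j\in J$ it confines $e^{-Y_j}$ to an interval of length $10\tau w_jt$. Its probability is thus at most
\[
\int_0^\infty p_{j_0}e^{-t/2}\prod_{j\in J\setminus\{j_0\}}(10\tau w_jp_jt)\,dt .
\]
Now sum over $J$.
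\end{proof}

For an $n$-simplex $J$, let $Z_J$ be the set where $Y_j\geq Y-\tau$ for all $j\in J$, and put $Z=\bigcup_JZ_J$. Let $Z'$ be the set where at least $n+2$ labels satisfy $Y_j\geq Y-2\tau$. By Lemma \ref{t4.3}, a given point lies in $Z$ with probability at most $C\tau^n$, and in $Z'$ with probability at most $C\tau^{n+1}$. So Proposition \ref{t2.4}(iii) gives
\begin{equation}\label{4.1}
\mu(Z)\leq CVT^n,\qquad\mu(Z')+\mu\big(Z\cap\{f\leq2,\ \zeta<1\}\big)\leq C(\tau+\e)VT^n .
\end{equation}

\subsection{The number of heavy simplices}\label{s4.3}

Let $0<\lambda<1$. Call an $n$-simplex $J$ \emph{heavy} if the subset $Z_J\cap\{\zeta=1\}$ of its leaf has volume at least $\lambda T^n$. Let $\mH$ be the set of heavy simplices. The leading term of the next estimate depends neither on $\lambda$ nor on $\bK$.

\begin{prop}\label{t4.4}
For large $E$, one has $\#\mH\leq CV+C_*\lambda^{-1}(\e^{1/6}+\tau)$.
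\end{prop}

\begin{proof}
We work on the support of $\zeta$. Put
\[
w_j=1+\frac{\sqrt E\,|dp_j|}{\max(p_j,p_*)},\qquad\mathcal R=|d\zeta|+\sqrt E\,|\nabla dy|+E^{-1/2}.
\]
By Proposition \ref{t2.4}(i) and (iv), we have $w_j\leq C_*$, $\sum_jp_jw_j\leq C$ and $|dw_j|\leq C_*\mathcal R$. For an $n$-simplex $J$, define
\[
\rho_J=2(1-\zeta)+\max_{j\in J}\,\max_i\frac{Y_i-Y_j}{\tau(w_i+w_j)},
\]
with $\rho_J=\infty$ where some $p_j$, $j\in J$, vanishes. Then $\rho_J\leq1$ on $Z_J\cap\{\zeta=1\}$.

Let $E$ be large. Where $\rho_J<2$, the labels of $J$ and the labels attaining the maximum satisfy $Y_i\geq Y-1$. For them, $|dY_i|\leq E^{-1/2}w_i$. Hence the sets $\{\rho_J\leq t\}$, $t<2$, are compact subsets of $\{\zeta>0\}$, and almost everywhere on them
\begin{equation}\label{4.2}
|d\rho_J|\leq T^{-1}+C_*\mathcal R .
\end{equation}

Let $v_J(t)$ be the volume of $\{\rho_J\leq t\}$, let $v_J$ be that of $\{\rho_J<2\}$, and let $e_J=\int_{\{\rho_J<2\}}\mathcal R\,dv$. The mean curvature of the immersion $\sqrt E\,y$ is at most $C\mathcal R$. The Michael--Simon inequality \cite{MS73} has a constant independent of the codimension. For almost every $t<2$ it gives
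\[
v_J(t)^{(n-1)/n}\leq C\,{\rm Area}\{\rho_J=t\}+Ce_J .
\]
If $J$ is heavy, then $v_J(t)\geq\lambda T^n$ for $t\geq1$. Divide by the left hand side, integrate over $1<t<2$, and use the coarea formula with \eqref{4.2}. We get $1\leq CT^{-1}v_J^{1/n}+C_*\lambda^{-1}T^{1-n}e_J$. One of the two terms is at least $1/2$, so
\begin{equation}\label{4.3}
1\leq CT^{-n}v_J+C_*\lambda^{-1}T^{1-n}e_J\qquad\text{for }J\in\mH .
\end{equation}

By Lemma \ref{t4.3}, at each point of $\{\zeta>0\}$ the expected number of $J$ with $\rho_J<2$ is at most $C\tau^n$. Proposition \ref{t2.4}(iii) and (iv) therefore give
\[
\sum_Jv_J\leq CVT^n,\qquad\sum_Je_J\leq C\left(\sqrt\e+E^{-1/2}\right)VT^n .
\]
Summing \eqref{4.3} over $\mH$ completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t0.1}}\label{s4.4}

We choose the parameters in the order $D$, $\lambda$, $\e$, $E$. Constants $C_D$ may depend on $D$ and on the data allowed for $C_*$. Apply Lemma \ref{t4.1} to the set $\mH$ of heavy simplices, and then Lemma \ref{t4.2} to the resulting cocycle $\bc$.

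Let $\gamma$ be a smooth step function, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Put
\[
\vartheta_j=\prod_i\gamma\Big(\frac{Y_j-Y_i}\tau\Big),\qquad\vartheta'_j=\prod_i\gamma\Big(1+\frac{Y_j-Y_i}\tau\Big),\qquad\chi=\gamma\Big(\sum_j\vartheta_j'-n-2\Big),
\]
where $\vartheta_j=\vartheta_j'=0$ if $p_j=0$. Then $\Theta=(\vartheta_j/\sum_i\vartheta_i)_j$ is a tame local map, and
\[
|d\Theta|+|d\chi|\leq C_*|dy|/\tau=C_*\sqrt E\,|dy|/T .
\]
On $\mM\times\mathbf T$, where the circle is given length $T$, consider $G=G_0\circ(\Theta\times{\rm id})$. Since $\Theta$ is homotopic to $p_0$,
\begin{equation}\label{4.4}
\deg G=m_D\langle\bc\rangle .
\end{equation}

The set $\{G\neq\infty\}$ lies over $Z$. Near a point of this set where $\chi<1$, the map $\Theta$ takes values in a single $n$-simplex $J$. So the formula $\Lambda=(1-\chi)\Lambda_J+\chi\Lambda_D$ defines a smooth function on $\{G\neq\infty\}$, equal to $\Lambda_J$ outside $Z'$. On $O=\{|G|_\infty<10\}$ we have
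\[
K_{n'}|dG|\leq C_*\Lambda\left(\sqrt E\,|dy|+1\right)/T .
\]
With this constant $C_*$, set $\eta=T/(C_*\Lambda)$. Then
\[
K_{n'}\eta|dG|\leq\sqrt E\,|dy|+1\leq2\sqrt{n/\e},\qquad\eta^2\geq\frac{\e^{-2/3}}{C_D},\qquad|d\log\eta|\leq\frac{C_D\sqrt E\,|dy|}T .
\]
For small $\e$ the hypothesis of Proposition \ref{t3.1} thus holds, and Proposition \ref{t2.4}(ii) gives $U\leq4-2f$.

The function $(4-2f)_+^{2n'}e^f$ is at most $C$. So for any Borel set $A\subset\{f\leq2\}$,
\begin{equation}\label{4.5}
\int_A(4-2f)_+^{n'}dv\leq C\big(\Vol(A)\,\mu(A)\big)^{1/2}\leq C\mu(A).
\end{equation}
We divide $Z\cap\{f\leq2\}$ into two parts. The first consists of the points outside $Z'$ that lie in $Z_J$ for a heavy $J$. There $\Lambda^{n'}\leq C_*m_D$, because $|\bc(J)|\leq C_*$. The second part is the rest. By \eqref{4.1} and the definition of $\mH$, it has volume at most $C_*(\lambda+\e+\tau)T^n$. Both parts have $\mu$-measure at most $CVT^n$. Proposition \ref{t3.1}, \eqref{4.4} and \eqref{4.5} now give
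\[
m_D|\langle\bc\rangle|\leq C_*m_D+C_D(\lambda+\e+\tau)^{1/2}.
\]
Combining this with Lemma \ref{t4.1} and Proposition \ref{t4.4}, we find
\[
\beta_d(\mM)\leq CV+\frac{C_*}D+C_D(\lambda+\e+\tau)^{1/2}+\frac{C_*}\lambda\left(\e^{1/6}+\tau\right).
\]
Let $E\to\infty$, then $\e\to0$, then $\lambda\to0$, and then $D\to\infty$. We obtain $\beta_d(\mM)\leq CV$, where $C$ depends only on $n$. Since $V$ was any number greater than $\int_\mM(k_-^F)^{n/2}dv$, Theorem \ref{t0.1} follows. \qed

\appendix

\section{Elliptic equations along the leaves}\label{sA}

Here we solve the two kinds of equations used above. For the first, compare \cite[Section 3]{O2}. We use the notation of Section \ref{s1.3} for a single function $z$.

\begin{lemma}\label{tA.1}
Let $z^-\leq z^+$ be tame. Let $\mathcal F(x,z,\sigma)$ be tame for $z$ in a uniform neighbourhood of $[z^-(x),z^+(x)]$ and $0\leq\sigma\leq1$, with $\inf\partial_z\mathcal F>0$. Put
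\[
\mathcal Q(z)=\dv_\mu X-\mathcal F(x,z,s^2).
\]
If $\mathcal Q(z^-)\geq0\geq\mathcal Q(z^+)$, then $\mathcal Q(z)=0$ has a tame solution with $z^-\leq z\leq z^+$.
\end{lemma}

\begin{proof}
On each leaf we solve $\mathcal Q(z)=(1-t)\mathcal Q(z^-)$, $0\leq t\leq1$, in the uniform H\"older space $C^{2,\alpha}$, starting from $z=z^-$. The zeroth order coefficient of the linearization is uniformly negative. So the linearization is invertible, and the set of solvable $t$ is open. The Omori--Yau maximum principle gives uniqueness and $z^-\leq z\leq z^+$.

For the gradient estimate, apply \eqref{1.2} to the graph with $\ell=1/W$. It gives $X(H)=-\Delta_f\ell/\ell-P$, and $P$ is bounded below in terms of $g$ and $f$. Along an Omori--Yau sequence for the infimum of $\ell$, we have $X(s^2)\to0$, and $X(H)$ is bounded above. On the other hand,
\[
X(H)=\partial_z\mathcal F\,s^2W+\partial_\sigma\mathcal F\,X(s^2)+O(1).
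\]
This bounds $\sup W$. The equation is then uniformly elliptic, and the De Giorgi--Nash and Schauder estimates bound all derivatives, uniformly in $t$ and in the leaf. So we reach $t=1$.

By these bounds and uniqueness, the solution depends continuously on the data, for smooth convergence on compact sets under uniform bounds. It is therefore Borel.
\end{proof}

\begin{lemma}\label{tA.2}
Let $0<u^-<u^+$ be constants. Let $\mathcal F(x,u)$ be tame for $u^-\leq u\leq u^+$, with $\inf\partial_u\mathcal F>0$ and $\mathcal F(x,u^-)\leq0\leq\mathcal F(x,u^+)$. Then $\Delta u=u\,\mathcal F(x,u)$ has a tame solution with $u^-\leq u\leq u^+$.
\end{lemma}

\begin{proof}
Choose $\Lambda$ so large that $\Lambda u-u\mathcal F(x,u)$ increases with $u$. Starting from $u^-$, iterate $u\mapsto(\Lambda-\Delta)^{-1}(\Lambda u-u\mathcal F(x,u))$. This gives an increasing sequence of Borel functions, bounded by $u^+$. The limit solves the equation, and it is tame by interior estimates.
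\end{proof}

\end{document}
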